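\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\ab}{\mathrm{ab}}

\title{Dehn surgery on links and $SU(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a unitary counterpart of Thurston's dimension estimate for character varieties. If $M\not\cong T^2\times I$ is a compact irreducible 3-manifold with nonempty incompressible boundary, then its irreducible $SU(2)$-representations restrict to a Lagrangian of full dimension in the character variety of $\partial M$. (For some manifolds with toral boundary and extra homology we must allow projective representations.) It follows that almost every Dehn surgery on any link in $S^3$, other than the unknot and the Hopf link, has an irreducible $SU(2)$-representation. We also constrain the limits of the exceptional surgeries, and extend the nontriviality of the $A$-polynomial to all non-split links with the same two exceptions.
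\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A 3-manifold is called \emph{$SU(2)$-abelian} if every homomorphism from its fundamental group to $SU(2)$ has abelian image. Much of what is known about such manifolds concerns surgeries on a nontrivial knot in $S^3$. Kronheimer and Mrowka \cite{km-su2} showed that slopes in $[0,2]$ never give one. Baldwin, Li, Sivek, and Ye \cite{blsy} showed the same for slope $3$ and infinitely many other slopes in $[3,5)$; see \cite{frw,li-ye,gme} for later progress. Without restricting the slope, Lin \cite{lin} bounded the distance between two $SU(2)$-abelian slopes, and Sivek and Zentner \cite{sz} proved that these slopes have at most one limit point. Behind the last result is the fact that a nontrivial knot group has an arc of irreducible representations whose restriction to the boundary is not constant \cite{zentner}.

To reach all closed 3-manifolds one needs links. Xie and Zhang \cite{xz} proved that every link in $S^3$ other than the unknot and the Hopf link has an irreducible $SU(2)$-representation. One representation says little about surgeries, however. Filling $n$ boundary tori imposes $n$ equations, so what is needed is a family whose boundary values have $n$ independent parameters. Over $SL_2(\C)$, Thurston's estimate \cite[Theorem 5.6]{thurston} gives an $n$-dimensional family through the holonomy of a hyperbolic structure. It rests on counting equations over $\C$, and gives no information about unitary representations. Our main theorem says that these attain the same dimension, whether or not the manifold is hyperbolic.

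All 3-manifolds below are compact, connected, and oriented.

\begin{definition}
Let $w$ be a closed 1-manifold in the interior of $M$. A \emph{$w$-twisted representation} of $M$ is a homomorphism $\pi_1(M\setminus w)\to SU(2)$ sending each meridian of $w$ to $-1$. It is \emph{irreducible} if its image is non-abelian.
\end{definition}

When $w$ is empty this is an ordinary representation. In general it induces a homomorphism $\pi_1(M)\to SO(3)$.

For a closed oriented surface $S$ of genus $g\ge1$, let $\X(S)$ be the space of conjugacy classes of representations $\pi_1(S)\to SU(2)$ which are non-central if $g=1$, and irreducible if $g\geq2$. This is a symplectic manifold, of dimension $2$ or $6g-6$ respectively. If $\partial M$ contains no spheres, let $\X(\partial M)$ be the product of these spaces over the components of $\partial M$. Its dimension is $2d(M)$, where
\[ d(M)=-\tfrac32\chi(\partial M)+\#\{\text{tori in }\partial M\} \]
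is the number in Thurston's estimate. Write
\[ \Lambda^w,\ \Lambda^w_{\ab}\subset\X(\partial M) \]
for the sets of points which are restrictions of irreducible, respectively abelian, $w$-twisted representations of $M$. Both are semi-algebraic.

\begin{theorem}\label{thm:main}
Let $M$ be an irreducible 3-manifold with nonempty incompressible boundary, other than $B^3$ and $T^2\times I$. Then there is a $w$ such that
\[ \dim\Lambda^w=\dim(\Lambda^w\setminus\Lambda^w_{\ab})=d(M). \]
We may take $w$ to be empty if $\partial M$ has a component of genus at least $2$, or if the map $H_1(\partial M;\Z/2)\to H_1(M;\Z/2)$ is surjective.
\end{theorem}

The last condition holds for every link exterior in a $\Z/2$-homology sphere. Thus the theorem applies, with $w$ empty, to every non-split link in $S^3$ except the unknot and the Hopf link, whose groups are abelian. It has long been known that $\Lambda^w$ is isotropic, and that it becomes an immersed Lagrangian away from the singular strata after a generic perturbation of the flatness equation \cite{herald}. The content of Theorem \ref{thm:main} is the lower bound for the unperturbed set.

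\subsection{Dehn surgery}
Suppose that $\partial M$ consists of tori $T_1,\dots,T_n$, so that $d(M)=n$, and fix a Euclidean norm on each $H_1(T_i;\R)$. A \emph{multislope} is a tuple $s=(s_1,\dots,s_n)$ of primitive classes $s_i\in H_1(T_i;\Z)$, and $M(s)$ is the corresponding filling.

\begin{theorem}\label{thm:filling}
Let $M$ and $w$ be as in Theorem \ref{thm:main}, with $\partial M$ a union of $n$ tori. There are a nonzero multilinear form $D$ on $\prod_iH_1(T_i;\R)$ and constants $c,C>0$ with the following property. If
\[ \delta(s):=\frac{|D(s_1,\dots,s_n)|}{|s_1|\cdots|s_n|}\ \ge\ C\big(\min_i|s_i|\big)^{-1/2}, \]
then $M(s)$ has at least $c\,\delta(s)^{2n}|s_1|\cdots|s_n|$ conjugacy classes of irreducible $w$-twisted representations.
\end{theorem}

\begin{corollary}\label{cor:density}
Let $L\subset S^3$ be any link other than the unknot and the Hopf link. Among the multislopes with all $|s_i|\le N$, the proportion for which surgery on $L$ is $SU(2)$-abelian tends to $0$ as $N\to\infty$.
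\end{corollary}

A \emph{limit multislope} of $M$ is a tuple $r$ of lines $r_i\subset H_1(T_i;\R)$ which is a limit of multislopes $s$ such that $M(s)$ is $SU(2)$-abelian and $\min_i|s_i|\to\infty$. Our next result shows that limit multislopes are governed by rational data and by essential surfaces.

\begin{theorem}\label{thm:limit}
Let $M$ be the exterior of a link in a $\Z/2$-homology sphere. Suppose that $M$ is irreducible and is not $S^1\times D^2$ or $T^2\times I$. There is an isotropic subspace $\h\subset H_1(\partial M;\R)$, defined over $\Q$, such that:
\begin{enumerate}
\item every limit multislope $r$ satisfies $\h\cap(r_1\oplus\dots\oplus r_n)\neq0$;
\item for every nonzero integral $v=(v_1,\dots,v_n)\in\h$, there is an essential surface in $M$ which has nonempty boundary of slope $v_i$ on each $T_i$ with $v_i\ne0$.
\end{enumerate}
In particular, if $\h=0$ then $M(s)$ is not $SU(2)$-abelian once all the $s_i$ are long enough.
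\end{theorem}

For $n=1$ this says that there is at most one limit slope, and that it is a boundary slope. Sivek and Zentner proved this for knots in $S^3$ \cite[Theorem 1.1]{sz}.

Boyer--Zhang \cite{bz} and Dunfield--Garoufalidis \cite{dg} deduced from \cite{km-su2} that the $A$-polynomial detects the unknot. For links, the $A$-polynomial is replaced by Tillmann's eigenvalue variety \cite{tillmann}. Malabre \cite{malabre} proved the corresponding nontriviality theorem for Brunnian links. We obtain it in general.

\begin{corollary}\label{cor:eigenvalue}
Let $L\subset S^3$ be a non-split link with $n$ components, other than the unknot and the Hopf link. Then its eigenvalue variety contains an irreducible subvariety of dimension $n$ which does not come from abelian representations.
\end{corollary}

\begin{remark}
An exceptional hypersurface is unavoidable in Theorem \ref{thm:filling}. The exterior of the connected sum of two Hopf links is a pair of pants times a circle, and its fillings have cyclic fundamental group whenever $s_1$ has distance one from the fiber and no $s_i$ is the fiber. On the other hand, our constants depend on $M$, and we do not determine where this hypersurface lies. So Theorem \ref{thm:filling} does not recover the uniform results on small slopes in \cite{km-su2,blsy}. Nor does it decide the conjecture of \cite{sz} that only torus knots have infinitely many $SU(2)$-abelian surgeries. We also do not know whether $w$ can always be taken to be empty.
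\end{remark}

\subsection{Proof outline}
We embed $M$ in a closed manifold $X$ whose instanton homology is nonzero. We arrange that every flat connection on $X$ restricts on $\partial M$ to a point of a compact set $\Gamma\subset\X(\partial M)$ of dimension $d(M)$. Holonomy perturbations in a collar of $\partial M$ move $\Gamma$ by twist flows, and finitely many of these flows span every tangent space of $\X(\partial M)$. If $\Lambda^w$ had dimension less than $d(M)$, then a generic small perturbation would move $\Gamma$ off it, leaving no generators for the instanton homology. Sivek and Zentner \cite{sz} perturbed the closure defining instanton knot homology in a similar way to find arcs of knot group representations.

For this to work, $\Gamma$ must avoid both the singular points of the character variety of $\partial M$, which the flows cannot move in every direction, and the restrictions of abelian representations. Usually we can take $\Gamma$ to be the set of representations which are traceless on a maximal system of curves. For some links, such as two-component links with odd linking number, every such set meets the abelian locus. In that case we fill one boundary torus, take a connected sum with $T^3$, and perturb along a knot running through both summands. This replaces one factor of $\Gamma$ by a figure-eight curve, in the manner of the ``earring'' of Hedden, Herald, and Kirk \cite{hhk}.

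Theorem \ref{thm:filling} then follows from the inverse function theorem. For Theorem \ref{thm:limit}, we show that a limit multislope forces a Lagrangian piece of $\Lambda^w$ to be ruled by affine subspaces, so that its Zariski closure is invariant under a subtorus.

\subsection{Organization}
We collect the facts we need about instanton homology and twist flows in \S\ref{sec:perturb}. The general position argument is in \S\ref{sec:tests}. In \S\ref{sec:construct} we build the manifolds $X$ and prove Theorem \ref{thm:main}. We prove Theorem \ref{thm:filling} and Corollary \ref{cor:density} in \S\ref{sec:filling}, and the remaining results in \S\ref{sec:limit}.

\section{Holonomy perturbations and twist flows}\label{sec:perturb}

We identify $SU(2)$ with the unit quaternions, and write $\im$ for the imaginary part. A closed 1-manifold $u$ in a closed 3-manifold $X$ is \emph{admissible} if it meets some closed oriented surface in an odd number of points. In this case $I_*(X)_u$ denotes instanton homology, with complex coefficients, for the bundle whose first Chern class is dual to $u$.

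\begin{theorem}\label{thm:nonzero}
Let $Y$ be closed and irreducible, and let $u\subset Y$ be admissible. Then $I_*(Y)_u\neq0$. Moreover $I_*(Y\#T^3)_{u\cup a}\neq0$, where $a\subset T^3$ is a circle factor.
\end{theorem}

\begin{proof}
Kronheimer and Mrowka \cite[Theorem 7.21]{km-excision} prove that the generalized $2$-eigenspace of the operator $\mu(\mathrm{pt})$ on $I_*(Y)_u$ is nonzero. Scaduto \cite[Theorem 1.3]{scaduto} identifies the second group with a sum of copies of the kernel of $\mu(\mathrm{pt})^2-4$ on $I_*(Y)_u$.
\end{proof}

Let $\gamma=\gamma_1\cup\dots\cup\gamma_k$ be a framed link in $X\setminus u$, with meridians $m_j$ and longitudes $l_j$. For $t\in\R^k$, a \emph{$t$-perturbed representation} is a $u$-twisted representation $\rho$ of the exterior of $\gamma$ such that
\begin{equation}\label{eq:perturbed}
\rho(m_j)=\exp\big(t_j\im\rho(l_j)\big)\qquad\text{for all }j.
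\end{equation}

\begin{lemma}\label{lem:exists}
If $u$ is admissible and $I_*(X)_u\ne0$, then there is a $t$-perturbed representation for every sufficiently small $t$.
\end{lemma}

\begin{proof}
Perturb the Chern--Simons functional by holonomy perturbations along the $\gamma_j$, using multiples of the trace as class functions. The critical points are flat outside the perturbation solid tori. For suitable multiples, proportional to the $t_j$, their holonomies satisfy \eqref{eq:perturbed}; see \cite[\S2]{km-su2}. When $t$ is small, this functional may be used to compute $I_*(X)_u$. If it had no critical points, the Floer complex would be zero.
\end{proof}

Let $c$ be a simple closed curve on a closed oriented surface $S$. The \emph{twist flow} $\Phi_c^t$ changes a representation $\rho$ of $\pi_1(S)$ by inserting $\exp(\pm t\im\rho(c))$ each time a loop crosses $c$, with the sign of the crossing. It preserves the abelian representations, the central ones, and their complements. On $\X(S)$ it is the Hamiltonian flow of a nonzero constant multiple of the function $\rho\mapsto\tr\rho(c)$, by Goldman \cite{goldman}. The following relation to holonomy perturbations appears in \cite{herald-kirk}.

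\begin{lemma}\label{lem:twist}
Give the knot $c\times\{\frac12\}\subset S\times[0,1]$ the surface framing. Let $\rho$ be a representation of its exterior satisfying \eqref{eq:perturbed} with parameter $t$. Then the restrictions of $\rho$ to $S\times\{0\}$ and $S\times\{1\}$ differ, up to conjugacy, by $\Phi_c^{\pm t}$. The sign depends only on orientations.
\end{lemma}

\begin{proof}
The longitude is isotopic to $c$ in either boundary surface. Pushing a loop from one boundary surface to the other inserts a meridian or its inverse at each crossing with $c$. By \eqref{eq:perturbed}, this meridian is sent to $\exp(t\im\rho(c))$.
\end{proof}

\begin{lemma}\label{lem:span}
There are finitely many simple closed curves on $S$ whose twist flows have generating vector fields that span every tangent space of $\X(S)$.
\end{lemma}

\begin{proof}
It suffices to show that the differentials of finitely many trace functions of simple closed curves span every cotangent space. The algebra generated by all trace functions is finitely generated \cite[\S1.4]{cs}. Resolving double points by means of the identity $\tr(xy)+\tr(xy^{-1})=\tr x\tr y$ expresses each generator as a polynomial in traces of simple closed curves. So it is enough to prove that the differentials of all trace functions span.

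On a torus with basis $x,y$, write $\rho=e^{i\theta}$. If $\rho$ is non-central, then at least two of $\sin\theta(x)$, $\sin\theta(y)$, and $\sin\theta(x+y)$ are nonzero. The corresponding two traces have independent differentials.

Now let $\rho$ be irreducible, and let $z$ be a cocycle on which all these differentials vanish. This means that $\tr(z(g)\rho(g))=0$ for all $g$. The image of $\rho$ spans the quaternions over $\R$. If $\sum a_g\rho(g)=0$, then for every $h$ the cocycle identity gives
\[ \sum_ga_g\tr\big(z(g)\rho(g)\rho(h)\big)=\sum_ga_g\Big(\tr\big(z(gh)\rho(gh)\big)-\tr\big(\rho(g)z(h)\rho(h)\big)\Big)=0, \]
and hence $\sum a_gz(g)\rho(g)=0$. Thus $\rho(g)\mapsto z(g)\rho(g)$ extends to a linear map of the quaternions, which is a derivation. Every derivation of the quaternions is inner, so $z$ is a coboundary.
\end{proof}

In particular, trace functions embed $\X(\partial M)$ in a Euclidean space as a smooth semi-algebraic set. Every semi-algebraic subset of it is a finite union of connected real analytic semi-algebraic submanifolds, which we call \emph{cells} \cite{bcr}.

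\section{The dimension of the boundary image}\label{sec:tests}

In this section we reduce Theorem \ref{thm:main} to the construction of a suitable closed manifold. We write $d=d(M)$, and start with the standard upper bound.

\begin{lemma}\label{lem:isotropic}
Every cell in $\Lambda^w$ is isotropic. In particular $\dim\Lambda^w\le d$.
\end{lemma}

\begin{proof}
The restriction map from twisted representations has a semi-algebraic section over the cell, and this section is smooth on a dense open subset. Locally on that subset, it gives a smooth family of flat $SO(3)$ connections on $M$. Two tangent vectors to the family are closed 1-forms $a,b$ with values in the adjoint bundle. The symplectic form evaluates on their restrictions as a multiple of
\[ \int_{\partial M}\tr(a\wedge b)=\int_Md\tr(a\wedge b)=0. \]
By continuity the form vanishes on the whole cell.
\end{proof}

\begin{definition}\label{def:test}
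A \emph{test} for $(M,w)$ consists of a closed 3-manifold $X\supset M$, an admissible $u\subset X\setminus\partial M$ with $u\cap M=w$ and $I_*(X)_u\neq0$, and a framed knot $\gamma_0\subset X\setminus(M\cup u)$, which may be omitted. We require that for every sufficiently small $\epsilon>0$ there be a compact set $\Gamma\subset\X(\partial M)$ such that:
\begin{enumerate}
\item[(T1)] $\Gamma$ is a finite union of submanifolds of dimension at most $d$;
\item[(T2)] if a $u$-twisted representation is given on each component of $X\setminus(\inte M\cup\gamma_0)$, and \eqref{eq:perturbed} holds along $\gamma_0$ with parameter $\epsilon$, then the restriction to $\partial M$ lies in $\Gamma$;
\item[(T3)] $\Gamma\cap\Lambda^w_{\ab}=\emptyset$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:test}
If $(M,w)$ admits a test, then $\dim(\Lambda^w\setminus\Lambda^w_{\ab})=d$.
\end{proposition}

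\begin{proof}
Apply Lemma \ref{lem:span} to each component of $\partial M$, and call the resulting curves $c_1,\dots,c_k$. Place them at distinct levels of a collar of $\partial M$ in $M\setminus w$, with their surface framings, to obtain knots $\gamma_1,\dots,\gamma_k$. Let $M_0\cong M$ be the complement of the collar.

We apply Lemma \ref{lem:exists} to the link $\gamma_0\cup\gamma_1\cup\dots\cup\gamma_k$. Fix $\epsilon>0$ so small that Definition \ref{def:test} applies, and that an $(\epsilon,t)$-perturbed representation exists for all $t$ near $0\in\R^k$. Such a representation restricts to a $w$-twisted representation $\rho$ of $M_0$. By (T2) and Lemma \ref{lem:twist}, the restriction of $\rho$ to $\partial M_0$ lies in $\Phi_t(\Gamma)$, where
\[ \Phi_t=\Phi_{c_1}^{\pm t_1}\circ\dots\circ\Phi_{c_k}^{\pm t_k} \]
if the curves are numbered outward from $M_0$.

The abelian twisted representations form a compact space, so $\Lambda^w_{\ab}$ is closed in $\X(\partial M)$. By (T3), it misses $\Phi_t(\Gamma)$ for small $t$. Hence $\rho$ is irreducible, and
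\begin{equation}\label{eq:meets}
\Phi_t(\Gamma)\cap(\Lambda^w\setminus\Lambda^w_{\ab})\neq\emptyset\qquad\text{for all small }t.
\end{equation}

Since $\Gamma$ is compact, Lemma \ref{lem:span} gives a ball $B\subset\R^k$ about $0$ such that $t\mapsto\Phi_t(x)$ is a submersion on $B$ for every $x\in\Gamma$. Suppose that $\Lambda^w\setminus\Lambda^w_{\ab}$ has dimension less than $d$. Let $\Lambda'$ be one of its cells, and let $\Gamma'$ be one of the submanifolds in (T1). As $\Lambda'$ has codimension at least $d+1$, the set
\[ \{(t,x)\in B\times\Gamma'\mid\Phi_t(x)\in\Lambda'\} \]
is a manifold of dimension at most $k+d-(d+1)<k$. Its projection to $B$ therefore has measure zero. There are finitely many pairs $(\Lambda',\Gamma')$, so this contradicts \eqref{eq:meets}. Lemma \ref{lem:isotropic} gives the opposite inequality.
\end{proof}

\section{Constructing tests, and Theorem \ref{thm:main}}\label{sec:construct}

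We use the manifold which appears in the definition of instanton knot homology \cite{km-excision}. Let $F$ be a torus with an open disk removed, let $a,b\subset F$ be simple closed curves meeting once, and set
\[ W=F\times S^1. \]
We regard $a$ as a curve in $F\times\{\mathrm{pt}\}$. Let $m$ and $f$ be the curves on $\partial W$ given by $\partial F$ and by the circle factor. Note that $W$ is irreducible with incompressible boundary, and is the exterior of a circle factor of $T^3$, whose meridian is $m$.

The torus $b\times S^1$ meets $a$ once. So an $a$-twisted representation $\rho$ of $W$ sends its two generators to anticommuting elements, and such elements are traceless. As $F\setminus a$ is connected, it follows that
\begin{equation}\label{eq:traceless}
\tr\rho(f)=0.
\end{equation}

\begin{lemma}\label{lem:closure}
Let $N$ be irreducible with nonempty incompressible boundary, let $w\subset N$, and let $\mathcal C$ be a nonempty family of disjoint essential simple closed curves on $\partial N$. There are a closed irreducible $Y\supset N$ and an admissible $u\subset Y$ with $u\cap N=w$, such that every $u$-twisted representation of $Y\setminus\inte N$ is traceless on each curve of $\mathcal C$.
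\end{lemma}

\begin{proof}
The double of $N$ is irreducible. Push the curves of $\mathcal C$ slightly into the second copy of $N$, and let $E$ be their exterior in the double. None of these curves is null-homotopic, so none lies in a ball, and thus $E$ is irreducible. It is not a solid torus, since it contains a $\pi_1$-injective closed surface of positive genus. Therefore $\partial E$ is incompressible.

Glue a copy of $W$ to each component of $\partial E$, attaching $f$ to the longitude given by the surface framing. The result $Y$ is irreducible. Let $u$ be the union of $w$ with the copies of $a$. It is admissible because of the tori $b\times S^1$. Each curve of $\mathcal C$ is freely homotopic in $Y\setminus(\inte N\cup u)$ to a copy of $f$, so the last claim follows from \eqref{eq:traceless}.
\end{proof}

\begin{proposition}\label{prop:higher}
Let $M$ be as in Theorem \ref{thm:main}. If $\partial M$ has a component of genus at least $2$, then $(M,\emptyset)$ admits a test.
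\end{proposition}

\begin{proof}
Let $\mathcal C$ consist of one essential curve on each torus in $\partial M$, and a pants decomposition of every other component. Take $(X,u)$ from Lemma \ref{lem:closure}, and omit $\gamma_0$. Then $I_*(X)_u\ne0$ by Theorem \ref{thm:nonzero}. Let $\Gamma$ be the set of conjugacy classes of representations of the components of $\partial M$ which are traceless on $\mathcal C$.

On a torus, these form a circle of non-central representations. Three traceless elements with product $1$ are simultaneously conjugate to $(i,j,-k)$, so on each pair of pants there is a single conjugacy class, and it is irreducible. Gluing the pairs of pants together adds one parameter for each curve. Thus $\Gamma$ is a compact semi-algebraic subset of $\X(\partial M)$ of dimension at most $d(M)$. This gives (T1), and Lemma \ref{lem:closure} gives (T2). Finally, $\Lambda^\emptyset_{\ab}$ is empty, because points of $\X(\partial M)$ are irreducible on a component of genus at least $2$.
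\end{proof}

For the rest of this section, $M$ is as in Theorem \ref{thm:main} and $\partial M=T_1\cup\dots\cup T_n$ consists of tori. Given $h\in H_2(M,\partial M;\Z)$, write the component of its boundary in $H_1(T_i;\Z)$ as
\[ \partial_ih=c_ir_i, \]
with $c_i\geq0$ and $r_i$ primitive. If $c_i=0$ we choose $r_i$ arbitrarily. Let $\rho=e^{i\theta}$ be an abelian $w$-twisted representation. Evaluating it on the boundary of a surface representing $h$, punctured along $w$, we find that
\begin{equation}\label{eq:abelian}
\sum_ic_i\,\theta(r_i)\equiv\pi\,(w\cdot h)\pmod{2\pi}.
\end{equation}
We will choose $\Gamma$ so that this relation fails on it.

\begin{proposition}\label{prop:circles}
If $\sum c_i$ is odd for some class $h$, then $(M,\emptyset)$ admits a test. If all the $c_i$ are even for some primitive class $h$, then $(M,w)$ admits a test for some $w$.
\end{proposition}

\begin{proof}
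In the first case let $w$ be empty. In the second, primitivity allows us to choose $w$ with $w\cdot h\not\equiv\frac12\sum c_i\pmod2$. Apply Lemma \ref{lem:closure} with $\mathcal C=\{r_1,\dots,r_n\}$, omit $\gamma_0$, and let $\Gamma$ be the product of the circles $\{\tr\rho(r_i)=0\}\subset\X(T_i)$. As before, the instanton homology is nonzero and (T1) and (T2) hold.

An abelian representation restricting to a point of $\Gamma$ would have $\theta(r_i)\equiv\pm\pi/2$ for all $i$. The left side of \eqref{eq:abelian} would then be an odd multiple of $\pi/2$ in the first case, and congruent to $\frac\pi2\sum c_i$ in the second. Either way \eqref{eq:abelian} fails, which proves (T3).
\end{proof}

The remaining case requires a Dehn filling.

\begin{lemma}\label{lem:slope}
Suppose that neither hypothesis of Proposition \ref{prop:circles} holds. Then $n\ge2$, and after reordering the tori there is a class $h$ such that $c_1+\dots+c_{n-1}$ is odd and the manifold obtained by filling $T_n$ along $r_n$ is irreducible with incompressible boundary.
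\end{lemma}

\begin{proof}
By assumption, for every primitive class the number of odd $c_i$ is even and positive. The group $H_2(M,\partial M;\Z)$ is nonzero and torsion-free. Hence $n\ge2$, and after reordering there is a class $h_0$ for which both $c_n$ and $c_1+\dots+c_{n-1}$ are odd.

We claim that $\partial_n$ has rank two. Otherwise its image is rationally spanned by some $r\in H_1(T_n;\Q)$. The image of $H_2(M,\partial M;\Q)$ in $H_1(\partial M;\Q)$ is Lagrangian, and $r$ is orthogonal to it, so $r$ belongs to it. There is then a primitive class whose boundary lies in $T_n$ alone. For this class at most one $c_i$ is odd, a contradiction.

The classes $h=h_0+2h'$ have the same parities of the $c_i$ as $h_0$. By the claim, the corresponding slopes $r_n$ are dense in the projective line of $H_1(T_n;\R)$.

Only finitely many fillings of $T_n$ are reducible \cite{gl}. Consider another boundary torus $T_i$. If no incompressible annulus joins $T_i$ to $T_n$, then $T_i$ compresses in at most three fillings of $T_n$ \cite[Theorem 1]{wu}. If there is such an annulus, with slope $r'$ on $T_n$, then since $M\not\cong T^2\times I$ the torus $T_i$ stays incompressible in every filling at distance greater than one from $r'$ \cite[Theorem 2.4.3]{cgls}. The slopes at distance at most one from $r'$ accumulate only at $r'$. The slopes to be avoided thus form a nowhere dense set, and we can choose $h$ as required.
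\end{proof}

\begin{proposition}\label{prop:earring}
If neither hypothesis of Proposition \ref{prop:circles} holds, then $(M,\emptyset)$ admits a test.
\end{proposition}

\begin{proof}
Take $h$ from Lemma \ref{lem:slope}. Let $N$ be the filling of $T_n$ along $r_n$, and let $K\subset N$ be its core. Apply Lemma \ref{lem:closure} to $N$ with $\mathcal C=\{r_1,\dots,r_{n-1}\}$ to obtain $(Y,u')$, and put
\[ X=Y\#T^3,\qquad u=u'\cup a. \]
Then $I_*(X)_u\neq0$ by Theorem \ref{thm:nonzero}.

Let $\gamma_0$ be the connected sum of $K\subset Y$ with the circle factor of $T^3$ whose exterior is $W$. The exterior of $\gamma_0$ is obtained by gluing the exterior of $K$ to $W$ along a meridional annulus, identifying $r_n$ with $m$. In particular it contains $M$, which we may push into its interior. Complete $r_n$ to a basis $r_n,l$ of $\pi_1(T_n)$, based on this annulus, and frame $\gamma_0$ so that its longitude is $lf$. Both $l$ and $f$ commute with the meridian $m=r_n$.

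Let $0<\epsilon<\pi/2$, and consider representations as in (T2). They are traceless on $r_1,\dots,r_{n-1}$. The one on the component containing $T_n$ satisfies \eqref{eq:traceless} and
\[ \rho(m)=\exp\big(\epsilon\im\rho(lf)\big). \]
Conjugate it so that $\rho(l)=e^{i\alpha}$ and $\rho(m)=e^{i\beta}$. We claim that
\begin{equation}\label{eq:eight}
\beta\equiv\pm\epsilon\cos\alpha\pmod{2\pi}.
\end{equation}
If $\rho(m)\neq1$, then $\rho(m)$ is non-central, so the traceless element $\rho(f)$, which commutes with it, equals $\pm i$. Then $\beta\equiv\epsilon\sin(\alpha\pm\pi/2)$, as claimed. If $\rho(m)=1$, then $\im\rho(lf)=0$, so $\rho(l)=\pm\rho(f)^{-1}$ is traceless. In this case both sides of \eqref{eq:eight} vanish.

The solutions of \eqref{eq:eight} contain no central representation, since $\alpha\in\pi\Z$ forces $\beta\equiv\pm\epsilon$. They therefore form a compact immersed curve in $\X(T_n)$. Let $\Gamma$ be the product of this curve with the circles $\{\tr\rho(r_i)=0\}$ for $i<n$. Then (T1) and (T2) hold.

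For an abelian representation restricting to a point of $\Gamma$, the left side of \eqref{eq:abelian} would be within $c_n\epsilon$ of an odd multiple of $\pi/2$, because $c_1+\dots+c_{n-1}$ is odd. So (T3) holds once $c_n\epsilon<\pi/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Propositions \ref{prop:higher}, \ref{prop:circles}, and \ref{prop:earring} provide a test in every case. The dimensions are then given by Proposition \ref{prop:test} and Lemma \ref{lem:isotropic}.

We used a nonempty $w$ only when $\partial M$ consists of tori and some primitive class $h$ has all $c_i$ even. The Poincar\'e dual of such an $h$ reduces to a nonzero class in $H^1(M;\Z/2)$ which vanishes on $\partial M$. No such class exists if $H_1(\partial M;\Z/2)\to H_1(M;\Z/2)$ is surjective.
\end{proof}

\section{Dehn filling}\label{sec:filling}

Let $M$ and $w$ be as in Theorem \ref{thm:filling}. A class $\theta\in H^1(\partial M;\R)$ determines a representation $e^{i\theta}$ of each boundary torus. Consider the preimage of $\Lambda^w\setminus\Lambda^w_{\ab}$ in the compact torus
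\[ \Hom(H_1(\partial M),U(1))\cong U(1)^{2n}. \]
This is a semi-algebraic set, and by Theorem \ref{thm:main} it contains a cell of dimension $n$. Shrinking the cell, we lift it to a connected real analytic submanifold
\[ U\subset H^1(\partial M;\R) \]
on which $\theta\mapsto e^{i\theta}$ is injective. By Lemma \ref{lem:isotropic}, $U$ is Lagrangian for the cup product pairing.

Given nonzero vectors $s_i\in H_1(T_i;\R)$, define the Lagrangian subspace
\[ E_s=\{\theta\in H^1(\partial M;\R)\mid\theta(s_i)=0\text{ for all }i\}. \]
For $x\in U$, choose a basis $e_1,\dots,e_n$ of $T_xU$ and set
\[ D_x(s_1,\dots,s_n)=\det\big(e_j(s_i)\big). \]
This form is multilinear, and it vanishes exactly when $T_xU\cap E_s\ne0$. It is not identically zero, because every Lagrangian subspace of $\R^{2n}$ is transverse to one of the $2^n$ coordinate Lagrangians \cite[\S41]{arnold}. Theorem \ref{thm:filling} therefore follows from the next statement.

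\begin{proposition}\label{prop:filling}
For every $x\in U$, the conclusion of Theorem \ref{thm:filling} holds with $D=D_x$.
\end{proposition}

\begin{proof}
Parametrize a neighborhood of $x$ in $U$ by a map $y\mapsto\theta_y$ from a closed ball about $0\in\R^n$, with $\theta_0=x$ and with partial derivatives $e_j$ at $0$. Define
\[ g_s(y)=\left(\frac{\theta_y(s_1)}{|s_1|},\dots,\frac{\theta_y(s_n)}{|s_n|}\right). \]
The first and second derivatives of $g_s$ are bounded independently of $s$, and its Jacobian determinant at $0$ has absolute value $\delta=\delta(s)$. The least singular value of $dg_s(0)$ is therefore at least a constant times $\delta$. By the inverse function theorem, $g_s$ is injective on a ball whose radius is a constant times $\delta$, and the image of this ball contains a coordinate cube of side $c_0\delta^2$. Here $c_0>0$ does not depend on $s$.

If $c_0\delta^2\min_i|s_i|\geq4\pi$, then this cube contains at least
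\[ \prod_i\frac{c_0\delta^2|s_i|}{4\pi} \]
points of the lattice $\prod_i(2\pi/|s_i|)\Z$. Each of them gives a $\theta\in U$ with $\theta(s_i)\in2\pi\Z$ for all $i$. An irreducible $w$-twisted representation of $M$ with boundary value $e^{i\theta}$ then sends every $s_i$ to $1$, and so extends over $M(s)$. A conjugacy class determines $e^{i\theta}$ up to inversion on each torus, so it arises from at most $2^n$ of these points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:density}]
We first note that for any nonzero multilinear form $D$, the proportion of multislopes with $\delta(s)<\eta$ has a limit superior, as $N\to\infty$, which tends to $0$ with $\eta$. Indeed, primitive vectors equidistribute in direction, and the zero set of $D$ has measure zero. The proportion of multislopes with $\min_i|s_i|$ below a fixed bound also tends to $0$.

If $L$ is non-split, then its exterior is irreducible and is neither $S^1\times D^2$ nor $T^2\times I$. Theorem \ref{thm:filling} applies with $w$ empty, and the corollary follows from these observations.

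If $L$ is a split union $L_1\sqcup L_2$, then each surgery on $L$ is a connected sum $Y_1\#Y_2$. The group $H_1(Y_j)$ has at most $|L_j|$ generators, and is presented by a matrix whose determinant is a nonzero multilinear form in the slopes. By the same observations, for all but a vanishing proportion of multislopes both determinants exceed $2^{|L|}$ in absolute value. Each $Y_j$ then has a non-central representation into $U(1)$. Placing these in two different maximal tori of $SU(2)$ gives an irreducible representation of $\pi_1(Y_1)*\pi_1(Y_2)$.
\end{proof}

\section{Limit multislopes and eigenvalue varieties}\label{sec:limit}

Now let $M$ be as in Theorem \ref{thm:limit}, so that we may take $w$ to be empty. We keep the Lagrangian $U$ from \S\ref{sec:filling}. Let
\[ V\subset G=\Hom(H_1(\partial M),\C^*) \]
be the Zariski closure of $e^{iU}$. The set $e^{iU}$ is a connected analytic semi-algebraic submanifold of the compact real form of $G$. Hence $V$ is irreducible of complex dimension $n$, and every proper subvariety of $V$ meets $e^{iU}$ in a set of measure zero.

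Let $\mathcal E\subset G$ be the set of $z$ for which there is a representation $\pi_1(M)\to SL_2(\C)$ whose restriction to each $\pi_1(T_i)$ has eigenvalues $z^{\pm1}$. Its Zariski closure is the eigenvalue variety of \cite{tillmann}. The set $\mathcal E$ is constructible and contains $e^{iU}$, so it contains a dense Zariski-open subset of $V$.

\begin{proof}[Proof of Corollary \ref{cor:eigenvalue}]
We have seen that $V$ lies in the eigenvalue variety. The boundary of a link exterior in $S^3$ carries all of its first homology. So if an abelian representation has unitary eigenvalues on the boundary, then these are also the eigenvalues of an abelian $SU(2)$-representation. The eigenvalues of abelian representations form a finite union of subtori of $G$. Since $U$ was chosen away from $\Lambda^\emptyset_{\ab}$, none of these subtori contains $V$.
\end{proof}

Let $H_V\subset G$ be the identity component of the stabilizer of $V$, and let $\h\subset H^1(\partial M;\R)$ be the real span of its cocharacters. This subspace is rational. It is tangent to $U$ at smooth points of $V$, and hence isotropic. Poincar\'e duality identifies $\h$ with a subspace of $H_1(\partial M;\R)$, and identifies $E_r$ with $r_1\oplus\dots\oplus r_n$. The next lemma is an elementary instance of the principle behind Ax's theorem \cite{ax}.

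\begin{lemma}\label{lem:ruled}
If $T_xU\cap E_r\neq0$ for all $x\in U$, then $\h\cap E_r\ne0$.
\end{lemma}

\begin{proof}
The dimension of $T_xU\cap E_r$ is a constant $k\ge1$ on some nonempty open set $U'\subset U$. After shrinking $U'$, the projection
\[ p:H^1(\partial M;\R)\to H^1(\partial M;\R)/E_r \]
maps $U'$ onto a submanifold $Z$ of dimension $n-k$, with connected fibers of dimension $k$. Since $T_xU$ and $E_r$ are both Lagrangian, the tangent space to the fiber through $x$ is
\[ P_x=T_xU\cap E_r=(T_xU+E_r)^\perp=\big(p^{-1}(T_{p(x)}Z)\big)^\perp. \]
This depends only on $p(x)$, so the fiber is an open subset of the affine space $x+P_x$.

A Laurent polynomial which vanishes on the exponential of this fiber vanishes on all of $e^{i(x+P_x)}$, by analyticity. Thus $V$ contains the coset $e^{ix}H_x$, where $H_x$ is the Zariski closure of the subgroup $e^{iP_x}$. This is a subtorus of $G$, and its cocharacters span a subspace containing $P_x$.

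There are only countably many subtori $H\subset G$, and for each of them the set $\{z\in V\mid zH\subset V\}$ is Zariski closed. We have shown that these sets, for $H$ ranging over the $H_x$, cover $e^{iU'}$. They cannot all meet it in measure zero, so one of them is all of $V$. For the corresponding $x$ we have $H_x\subset H_V$, and therefore $0\ne P_x\subset\h\cap E_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Let $r$ be a limit multislope. If $D_x(r)\neq0$ for some $x\in U$, then Proposition \ref{prop:filling} gives an irreducible representation of $M(s)$ for all sufficiently long $s$ near $r$, which is impossible. So $T_xU\cap E_r\ne0$ for all $x\in U$, and Lemma \ref{lem:ruled} proves (1).

For (2), let $v\in\h$ be nonzero and integral, and let $\tau\mapsto\tau^v$ be the corresponding one-parameter subgroup of $H_V$. Choose $z$ in a Zariski-open subset of $V$ contained in $\mathcal E$. Then $z\tau^v\in\mathcal E$ for all but finitely many $\tau\in\C^*$. There is therefore an irreducible curve of pairs $(\rho,\tau)$, on which $\tau$ is not constant, such that $\rho:\pi_1(M)\to SL_2(\C)$ has boundary eigenvalues $(z\tau^v)^{\pm1}$. Along this curve,
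\[ \tr\rho(g)=z(g)\,\tau^{v_i\cdot g}+z(g)^{-1}\tau^{-v_i\cdot g}\qquad\text{for }g\in\pi_1(T_i). \]
At an ideal point where $\tau$ has a pole, this trace has a pole exactly when $v_i\cdot g\neq0$. Culler--Shalen theory associates an essential surface to this ideal point. On each $T_i$ where some trace has a pole, the surface has nonempty boundary, whose slope is the unique one with bounded trace; see \cite{cs}, \cite[\S1.3]{cgls}, and \cite{tillmann}. That slope is $v_i$.

Finally, if $\h=0$ then there are no limit multislopes, by (1). The last assertion follows because a product of projective lines is compact.
\end{proof}

\end{document}
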